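\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\hvol}{\widehat{\rm vol}}
\newcommand{\Eu}{{\rm Eu}}
\newcommand{\CC}{{\rm CC}}
\newcommand{\ini}{{\rm in}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\vphi}{\varphi}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{dfpr}[thm]{Definition-Proposition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Local Euler numbers of klt singularities and the Gauss--Bonnet formula on singular K\"ahler--Einstein threefolds}
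\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We attach to every klt pair, in any dimension, a constructible function $e$, the local Euler number. It is defined algebraically from the minimizers of the normalized volume, and on surfaces it is a quarter of the normalized volume. Let $(X,\omega)$ be a non-collapsed Gromov--Hausdorff limit of polarized K\"ahler--Einstein threefolds. With no assumption on its singularities or tangent cones, we prove:
\begin{enumerate}
\item[(1)] the Euler form $c_3(\omega)$ has a principal value integral, equal to the Euler characteristic of $X$ weighted by $e$;
\item[(2)] at each point, $e$ is the sum of the volume density and the density of the $L^2$ norm of the curvature.
\end{enumerate}
The first statement holds in every dimension when the tangent cones have smooth links. De Borbon and Spotti expected such a formula with the volume density as the weight. Our results show that this expectation fails in dimension three, and identify the correct weight.
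\end{abstract}

\tableofcontents

\section{Introduction}

On a compact complex orbifold, the integral of the top Chern form is the Euler characteristic in which a point with isotropy group $G$ has weight $1/|G|$ \cite{Sat57}. Singular K\"ahler--Einstein metrics live on klt pairs, whose singularities are usually not quotients. It is natural to ask what the weight of such a point should be.

For surface pairs, Langer \cite{Lan03} defined a local Euler number $e_{\rm orb}$ and proved a Miyaoka--Yau inequality with these weights. De Borbon and Spotti \cite{BS17} proposed that it is the volume density of the K\"ahler--Einstein metric. In dimension $n$ the algebraic form of this density is
\[
\nu(x)=\hvol(x,X,\Delta)/n^n,
\]
where $\hvol$ is the normalized volume of \cite{Li18a}. From the semistability of the canonical extension of the tangent sheaf, C.~Li deduced the following.

\begin{thm}[\cite{Li18b}]\label{thm-Li}
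At a two-dimensional log Fano cone singularity, $e_{\rm orb}=\nu$.
\end{thm}

For a constructible function $\vphi$, write $\int_X\vphi\,d\chi=\sum_c c\,\chi(\vphi^{-1}(c))$, where $\chi$ is the Euler characteristic with compact supports. The higher dimensional part of the proposal of de Borbon and Spotti contains the following expectation.

\begin{conj}[see \cite{BS17}]\label{conj}
For a singular K\"ahler--Einstein metric $\omega$ on a projective klt variety $X$ of dimension $n$, the Chern--Weil integral of $c_n(\omega)$ equals $\int_X\nu\,d\chi$.
\end{conj}

The work on Chern numbers of klt varieties that followed \cite{Li18b} is mostly about $c_2$, and uses that these varieties are orbifolds in codimension two; see \cite{GP26,HI26} and the references there. For the top Chern form, formulas are known for orbifolds, for cone manifolds \cite{McM17}, and for metrics induced from a smooth ambient space, where the weight is MacPherson's local Euler obstruction (see \cite{AG19}). An isolated conical point can be treated by Chern's formula with boundary. To our knowledge no formula was known for general singular K\"ahler--Einstein threefolds.

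We first construct the weight.

\begin{thm}\label{thm-e}
Every complex klt pair $(X,\Delta)$ with rational coefficients carries a canonical constructible function $e=e_{X,\Delta}:X(\bC)\to\bR$, given by Definition-Proposition \ref{def-e}. It has the following properties, where $n=\dim X$.
\begin{enumerate}
\item It is compatible with \'etale maps, and equals $1$ at smooth points outside $\Delta$.
\item If $\pi:(X',\Delta')\to(X,\Delta)$ is a finite Galois morphism with group $G$ and $K_{X'}+\Delta'=\pi^*(K_X+\Delta)$, then $e(x')=|G_{x'}|\,e(\pi(x'))$. In particular $e=1/|G|$ at a quotient singularity with local group $G$ and no boundary.
\item If $n\le2$, then $e=\nu$.
\item Let $S$ be a K-semistable Fano manifold and $L$ a line bundle with $-K_S\sim_\bQ\lambda L$, $\lambda>0$. At the vertex of the affine cone over $(S,L)$,
\[
e=\frac{\lambda}{n}\int_S\frac{c(T_S)}{1+c_1(S)/n}.
\]
\end{enumerate}
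\end{thm}

The idea of the definition is as follows. Give weights to functions at $x$ by the minimizing valuation, scaled to have log discrepancy $n$. The $e$-weighted Euler characteristic of the Milnor fibre of a general function of weight $s$ is a polynomial in $s$, and $e(x)$ is its value at $s=1$. In other words, $e(x)$ is the Euler number of the Milnor fibre of a linear function, although there is usually no function of weight one.

By (3) and Theorem \ref{thm-Li}, $e$ extends Langer's number of a surface cone. MacPherson's transformation \cite{Mac74} turns $e$ into a total Chern class $c_*(e)\in A_*(X)_\bR$. So every klt pair has orbifold Chern classes in all degrees, and by (2) they are multiplicative under crepant Galois covers.

\begin{defn}
A limit space of dimension $n$ is a Gromov--Hausdorff limit $(X,\omega)$ of $n$-dimensional compact K\"ahler manifolds $(M_i,\omega_i)$ of bounded diameter, where $\omega_i\in2\pi c_1(L_i)$, ${\rm Ric}(\omega_i)=\kappa\omega_i$, and $K_{M_i}=L_i^{-\kappa}$ for some $\kappa\in\{-1,0,1\}$.
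\end{defn}

By \cite{DS14}, $X$ is a projective klt variety and $\omega$ is a singular K\"ahler--Einstein metric. Every $\bQ$-Gorenstein smoothable K-polystable Fano variety is a limit space \cite{LWX19}. Our main result is the following Gauss--Bonnet formula.

\begin{thm}\label{thm-GB}
Let $(X,\omega)$ be a limit space of dimension $n$. Assume that $n=3$, or that all tangent cones of $X$ have smooth links. Then
\[
{\rm p.v.}\int_{X_{\rm reg}}c_n(\omega)=\int_Xe\,d\chi .
\]
\end{thm}

The principal value is taken by cutting off smoothed Milnor tubes around finitely many points and shrinking them at the rate of the metric; see Definition \ref{def-pv}. The theorem includes the existence of this limit and its independence of the choices in that definition.

In dimension three the algebraic number $e(x)$ has a metric meaning.

\begin{thm}\label{thm-density}
Let $(X,\omega)$ be a limit space of dimension three. At every $x\in X$ the curvature density
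\[
E(x)=\lim_{R\to0}\frac1{\pi R^2}\int_{B(x,R)\cap X_{\rm reg}}c_2(\omega)\wedge\omega
\]
exists and is nonnegative, and
\[
e(x)=\frac{\hvol(x,X)}{27}+E(x).
\]
If $x$ is an isolated singularity which is not a quotient, then $E(x)>0$.
\end{thm}

So Conjecture \ref{conj} fails for every three-dimensional limit space with such a singularity. For example, a node has $\nu=16/27$ and $e=40/27$, and an $A_k$ point with $k\ge3$ has $\nu=1/2$ and $e=2$. For a cone over a surface $S$, Theorem \ref{thm-e}(4) gives
\[
e-\nu=\frac\lambda9\big(3c_2(S)-c_1(S)^2\big).
\]
This is a multiple of the Bogomolov discriminant of the canonical extension of $T_S$. Thus $e\ge\nu$ is a local form of the Miyaoka--Yau inequality of \cite{Li18b}. Over a curve there is no discriminant, which explains the equality in dimension two.

The difficulty in Theorem \ref{thm-GB} is that $c_3(\omega)$ is cubic in the curvature, while the available estimate \cite{JN21} is quadratic. The function $|\Rm|^3$ is not integrable even at the vertex of a non-flat cone. Moreover, the tangent cone may be singular along curves near which $X$ is smooth, and then $|\Rm|^2$ concentrates along these curves at every scale. We use no model for the metric there. Instead we write $c_3=dd^cG$, where $G$ is built from the curvature and the Hessian of one holomorphic function. We then show, by two weighted integral estimates, that only one term of $G$ concentrates, and that its contribution is topological.

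Section \ref{sec-e} constructs $e$ and proves Theorem \ref{thm-e}. Section \ref{sec-GB} proves Theorem \ref{thm-GB}. Section \ref{sec-app} contains the proof of Theorem \ref{thm-density} and the examples. Throughout, $dd^c=\frac{\ii}{2\pi}\partial\bar\partial$.

\section{Local Euler numbers in all dimensions}\label{sec-e}

\subsection{General constructions}

Let $(z,\zeta)$ be the coordinates of $T^*\bC^N$, and let $T^*_V$ be the conormal variety of an irreducible variety $V\subset\bC^N$. A real constructible function has a unique expression $\vphi=\sum n_V\Eu_V$ by local Euler obstructions. Its characteristic cycle is
\[
\CC(\vphi)=\sum(-1)^{\dim V}n_VT^*_V .
\]
This identifies constructible functions with conic Lagrangian cycles. We use two standard forms of the microlocal index formula; see \cite[Chapter IX]{KS90} and \cite{Sch04}.

\begin{enumerate}
\item[(I)] Let $f$ be holomorphic near $y$, and suppose the graph of $df$ meets the $T^*_V$ only over $y$. Let $M_{f,y}$ be the Milnor fibre. Then the local intersection number of $\CC(\vphi)$ with this graph is
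\[
\mu(\vphi,f;y)=\vphi(y)-\int_{M_{f,y}}\vphi\,d\chi .
\]
We omit $y$ when $y=0$.
\item[(II)] Let $\vphi_j=\sum_kn_k\Eu_{V_{k,j}}$, and suppose each $T^*_{V_{k,j}}$ converges as a cycle. The limits are conic Lagrangian, so $\CC(\vphi_j)\to\CC(\vphi_\infty)$ for a constructible function $\vphi_\infty$. Take a Whitney stratification whose conormals contain these limits. Let $D$ be a compact real analytic submanifold with boundary, with $D$ and $\partial D$ transverse to the strata. Then $\int_D\vphi_j\,d\chi=\int_D\vphi_\infty\,d\chi$ for large $j$.
\end{enumerate}
In (II), both sides are intersection numbers with the conormal cycle of $D$, and transversality keeps the intersections in a compact set.

Fix $w\in\bR_{>0}^N$ and put $t^w={\rm diag}(t^{w_a})$. Linear maps act on $T^*\bC^N$ by their cotangent lifts. For a cycle $\Lambda$ put $\ini_w\Lambda=\lim_{t\to\infty}t^w\Lambda$, and define $\ini_w\vphi$ by $\CC(\ini_w\vphi)=\ini_w\CC(\vphi)$.

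For $s>\max w_a$, give $z_a$ the weight $w_a$ and $\zeta_a$ the weight $s-w_a$. Let $F^m\subset\cO_{\Lambda,0}$ be the ideal generated by the monomials of weight at least $m$, where $\Lambda=T^*_V$. Set
\[
\vol_{w,s}(\Lambda)=\lim_{m\to\infty}\frac{N!}{m^N}\dim\cO_{\Lambda,0}/F^m ,
\]
and extend this linearly to cycles. We define
\begin{equation}
\mu_{\vphi,w}(s)=\prod_a(s-w_a)\cdot\vol_{w,s}(\CC(\vphi)).
\end{equation}
This depends only on the analytic germ at $0$. Up to normalization it is the equivariant multiplicity of $\ini_w\CC(\vphi)$ in the sense of Joseph and Rossmann \cite{Ros89}. For $\vphi=1_{\bC^N}$ it is $\prod_a(1-s/w_a)$, and for $\vphi=1_{\{0\}}$ it is $1$.

\begin{lem}\label{lem-mu}
\begin{enumerate}
\item $\mu_{\vphi,w}$ is a polynomial of degree at most $N$, and depends continuously on $w$. It equals $\mu_{\ini_w\vphi,w}$, and is unchanged when $w$ and $s$ are scaled together.
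\item Let $w$ be integral and let $f$ be $w$-homogeneous of degree $s>\max w_a$. If the graph of $df$ meets the cycles $\ini_wT^*_V$ only at the origin, then $\mu(\vphi,f)=\mu_{\vphi,w}(s)$. This applies to a general member of any linear system of such polynomials without base points on the sets $\ini_wV\setminus\{0\}$.
\item $\mu_{\vphi,w}(0)=\vphi(0)$.
\item Embed $\bC^N$ in $\bC^{N+1}$ as the graph $z_0=g(z)$ of a holomorphic germ of $w$-order at least $w_0>0$, and give $z_0$ the weight $w_0$. Then $\mu_{\vphi,w}$ does not change.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The volume of $\Lambda=T^*_V$ is computed by its ideal of lowest weight forms, whose cycle is $\ini_w\Lambda$. This ideal does not depend on $s$, because the ideal of $\Lambda$ is homogeneous in $\zeta$. Degenerate it further to a monomial ideal. The volume becomes a sum of reciprocals of products of $N$ of the $2N$ weights, with coefficients independent of $s$. This gives polynomiality. The volume is monotone in each of the $2N$ weights and homogeneous of degree $-N$, so it is continuous.

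(2) The equations $\zeta_a-\partial_af$ have degrees $s-w_a$ and form a homogeneous system of parameters of ${\rm gr}\,\cO_{\Lambda,0}$. The formula is therefore the weighted B\'ezout theorem.

The components of $\ini_w\Lambda$ are conormals of $\bC^*$-invariant varieties, so their covectors annihilate the Euler vector field. Hence the graph of $df$ misses them where $f\ne0$. Along $\{f=0\}\setminus\{0\}$ it misses them by Bertini's theorem, applied to a Whitney stratification. Finally $df(0)=0$.

(3) We may assume that $w$ is integral and that $\vphi$ takes integer values. Apply (II) to the unit ball $D$. By the local conic structure,
\[
(\ini_w\vphi)(0)=\int_D\ini_w\vphi\,d\chi=\int_{t^{-w}D}\vphi\,d\chi=\vphi(0)\qquad(t\gg1).
\]
So we may assume that $\vphi$ is $\bC^*$-invariant. Put $\ell=\prod w_a$, and take $s$ large and divisible by $\ell$. By (I) and (2),
\[
\vphi(0)-\mu_{\vphi,w}(s)=\int_{\{f=1\}}\vphi\,d\chi .
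\]
The $s$-th roots of unity act on $\{f=1\}$ with stabilizers of order dividing $\ell$. So the right side is an integer divisible by $s/\ell$. A rational polynomial with this property for all such $s$ vanishes at $0$.

(4) The coordinate change $z_0\mapsto z_0-g(z)$ preserves the filtration on $T^*\bC^{N+1}$, so we may take $g=0$. Each conormal variety is then multiplied by the $\zeta_0$-line, and its volume is divided by $s-w_0$.
\end{proof}

\subsection{Euler numbers for klt pairs}

Let $x$ be a closed point of an $n$-dimensional klt pair $(X,\Delta)$. By definition, $\hvol(x,X,\Delta)$ is the infimum of $A(v)^n\vol(v)$ over valuations centered at $x$, where $A$ is the log discrepancy. We need the following results.

\begin{thm}[\cite{Blu18,Xu20,XZ21,XZ25,LX18,BL21}]\label{thm-SD}
There is a unique minimizer $v_x$ with $A(v_x)=n$. It is quasi-monomial. Its graded ring is finitely generated and defines a K-semistable log Fano cone. Minimizers are compatible with \'etale maps, and under a crepant Galois cover the minimizer upstairs restricts to the minimizer downstairs. In a $\bQ$-Gorenstein family of klt germs, $\hvol$ is constructible and lower semicontinuous.
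\end{thm}

An \emph{adapted chart} at $x$ is an embedding of the germ $(X,x)$ in $(\bC^N,0)$, with weights $w$, such that each ideal $\{v_x\ge m\}$ is generated by the monomials of weight at least $m$. Such charts exist by finite generation. The union of two adapted charts is obtained from either of them by the operation in Lemma \ref{lem-mu}(4). Hence, for $\vphi$ constructible on $X$, the polynomial
\[
\mu_{\vphi,x}:=\mu_{\vphi,w}
\]
does not depend on the adapted chart.

\begin{lem}\label{lem-generic}
Let $Z\subsetneq X$ be an irreducible subvariety of dimension $d$, and let $\vphi$ be constructible. There is a polynomial $Q$ such that
\[
\mu_{\vphi,x}(s)=(1-s)^dQ(s)
\]
for all $x$ in a dense open subset of $Z$. It is the polynomial of the restriction of $\vphi$ to a transversal slice at $x$. In particular $Q=1$ for $\vphi=1_Z$.
\end{lem}

\begin{proof}
Choose $d$ functions $y$ which are generically \'etale coordinates on $Z$. After shrinking and an \'etale base change, they present $(X,\Delta)$ as a family of klt germs $(X_b,\Delta_b,x_b)$ over a smooth base $B$, with section $Z$. We shrink $B$ and pass to \'etale covers freely.

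We first find an adapted chart. Take the minimizer of the geometric generic fibre, a log smooth model on which it is monomial, and an adapted chart $(z,w)$ for it. These spread out over $B$. By generic flatness we get valuations $v_b$ whose filtrations are given by $(z,w)$, whose graded rings form a flat family, and which have $A(v_b)=n-d$ and constant volume. The number $\hvol(x_b,X_b,\Delta_b)$ is constructible, and for very general $b$ it is that of the geometric generic fibre. So we may assume that every $v_b$ is the minimizer.

Give the functions $y-y(b)$ weight $1$. By flatness, the weights $(w,1)$ define a valuation $v$ at $x_b\in X$ with graded ring ${\rm gr}_{v_b}[y]$. It has $A(v)=n$ and $\vol(v)=\vol(v_b)$.

Rescaling $y$ degenerates $(X,x_b)$ to $X_b\times\bC^d$. The minimizer of this product is $(\bC^*)^d$-invariant by uniqueness, so it is given by a valuation $v'$ on $X_b$ and weights $a_1,\dots,a_d$. By the AM--GM inequality, its normalized volume is
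\[
\Big(A(v')+\sum a_i\Big)^n\frac{\vol(v')}{\prod a_i}
\ \ge\ n^n\,\frac{A(v')^{n-d}\vol(v')}{(n-d)^{n-d}}\ \ge\ n^n\vol(v_b).
\]
Lower semicontinuity now shows that $v=v_{x_b}$. Thus $(z,y-y(b))$, with weights $(w,1)$, is an adapted chart.

It remains to treat $\vphi=\Eu_V$, where $V\subset\bC^N\times B$ dominates $B$. Let $\Lambda=T^*_V$, and let $\eta$ be the cotangent coordinates dual to $y$. The cycle $\Lambda'=\ini_{(w,0)}\Lambda$ is conic Lagrangian. So $\Lambda'\cap\{z=\zeta=0\}$ is a conic isotropic subset of $T^*B$, and after shrinking $B$ it lies in the zero section.

By generic flatness, the volume of $\Lambda$ with $y$ of weight $1$ equals the volume of the fibre $\Lambda_b$, and is independent of $b$. On $\Lambda_b$ consider three filtrations: the one generated by $(z,\zeta)$ alone, the one in which $\eta$ has weight $s-1$, and the one in which $\eta$ has weight $s$. Each is contained in the next. By the previous paragraph, the graded ring of the third is finite over $\bC[z,\zeta]$. So all three have the same volume. The projection $\Lambda_b\to T^*_{V_b}$ is finite near the origin and birational on each component. Therefore this volume is $\vol_{w,s}(T^*_{V_b})$.

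The coordinates $\eta$ contribute the factor $(s-1)^d$ to $\mu$, and $\dim V=\dim V_b+d$. Finally $\Eu_V|_{X_b}=\Eu_{V_b}$ for general $b$. This proves the formula.
\end{proof}

\begin{dfpr}\label{def-e}
There is a unique constructible function $e$ on $X$, equal to $1$ on a dense open set, with the following property: for every irreducible $Z\subsetneq X$ and general $x\in Z$, the polynomial $\mu_{e,x}(s)$ vanishes at $s=1$ to order greater than $\dim Z$. We call $e(x)$ the local Euler number of $(X,\Delta)$ at $x$.
\end{dfpr}

\begin{proof}
Call $\vphi$ good on an open set $U$ if the condition holds for all $Z$ meeting $U$. The function $1_X$ is good on $X_{\rm reg}\setminus\Delta$, where its polynomial is $(1-s)^n$. Suppose $\vphi$ is good on $U$, and let $Z$ be a component of $X\setminus U$. With $Q$ as in Lemma \ref{lem-generic}, the function $\vphi-Q(1)1_Z$ is good on the union of $U$ and a dense open subset of $Z$. Existence follows by noetherian induction.

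If two solutions differ, let $Z$ be a component of the closure of the set where they differ. At a general point of $Z$ their polynomials differ by $c(1-s)^{\dim Z}$ with $c\ne0$. This is a contradiction.
\end{proof}

Taking $Z$ to be a point, and using Lemma \ref{lem-mu}(3), we get
\begin{equation}\label{eq-01}
\mu_{e,x}(1)=0,\qquad\mu_{e,x}(0)=e(x)\qquad\text{for every }x\in X.
\end{equation}
The polynomial $P_x(s)=e(x)-\mu_{e,x}(s)$ only involves the values of $e$ away from $x$. By (I) and Lemma \ref{lem-mu}(2), it interpolates the Euler integrals of $e$ over Milnor fibres. Equation \eqref{eq-01} says that $e(x)=P_x(1)$. The definition is modelled on the formula of L\^e and Teissier \cite{LT81} for $\Eu_X$, which corresponds to giving every coordinate weight one.

\begin{proof}[Proof of Theorem \ref{thm-e}]
(1) follows from uniqueness.

(2) Put $\vphi(x')=|G_{x'}|e(\pi(x'))$. Fix $x'$ and let $x=\pi(x')$. The push-forward of the germ of $\vphi$ at $x'$ is $|G_{x'}|e$. By uniqueness it suffices to prove $\mu_{\vphi,x'}=|G_{x'}|\mu_{e,x}$.

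Extend an adapted chart $(z,w)$ at $x$ to an adapted chart $(z,z';w,w')$ at $x'$. The valuation $v_{x'}$ is $G_{x'}$-invariant. So each $z'_b$ satisfies a monic equation whose $k$-th coefficient is a power series in $z$ of $w$-order at least $kw'_b$. This remains true if we replace $w$ by slightly larger and $w'$ by slightly smaller rational weights. For these weights, $\ini X'$ meets $\{z=0\}$ only at the origin. Hence Lemma \ref{lem-mu}(2) applies on both spaces to a general homogeneous $f(z)$ of sufficiently divisible degree. The Milnor fibre of $f\circ\pi$ is the preimage of that of $f$. By (I), the two polynomials agree up to the factor $|G_{x'}|$. Now let the weights tend to $(w,w')$.

(3) On a curve, at a point with coefficient $a$, a coordinate has weight $1/(1-a)$. So $P_x(s)=(1-a)s$ and $e=1-a$. By Lemma \ref{lem-generic}, $e=1-a$ also at a general point of a boundary divisor with coefficient $a$.

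Let $n=2$, and let $(X_0,\Delta_0)$ be the cone of Theorem \ref{thm-SD}. The surface $X_0\setminus\{0\}$ is smooth, and on it $\ini_we$ equals one minus the coefficient of $\Delta_0$. Take a $\bC^*$-action given by a primitive integral Reeb vector, with valuation $v$ and quotient $(\mathbb P^1,\Delta_S)$. Then $-(K_{\mathbb P^1}+\Delta_S)$ has degree $A(v)\vol(v)$. For general $f$ of degree $s$, the curve $\{f=1\}$ is an orbifold cover of degree $s$ of the complement of $s\,\vol(v)$ general points. Its weighted Euler characteristic is therefore
\[
s\big(A(v)\vol(v)-s\,\vol(v)\big).
\]
By scaling and continuity, $P_x(s)=\vol(v_x)(2s-s^2)$. So $e(x)=\vol(v_x)=\nu(x)$.

(4) Here $v_x=\frac n\lambda{\rm ord}_S$ by \cite{LL19,LX18}. The Milnor fibre of a general $f\in H^0(S,kL)$ is a $k$-fold covering of the complement of a smooth member of $|kL|$. Its Euler characteristic is $k\int_Sc(T_S)/(1+kL)$. The weight $s=1$ corresponds to $k=\lambda/n$.
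\end{proof}

\section{The Gauss--Bonnet formula}\label{sec-GB}

In this section $(X,\omega)$ is as in Theorem \ref{thm-GB}. There is a finite set $\Sigma$ such that $\omega$ is a smooth orbifold metric on $X\setminus\Sigma$. If all links are smooth, we take $\Sigma=X_{\rm sing}$. If $n=3$, this is the orbifold regularity theorem of Li and Tian \cite{LT19}. It is stated there for $\kappa=1$, and its proof does not depend on the sign of $\kappa$. By Theorem \ref{thm-e}, $e(y)=1/|G_y|$ for $y\notin\Sigma$, where $G_y$ is the isotropy group. We may add any point to $\Sigma$.

\subsection{Tangent cones and the principal value}

Fix $x\in\Sigma$, and put $\omega_j=4^j\omega$. The following proposition collects the other analytic results that we use.

\begin{prop}\label{prop-DS}
The spaces $(X,\omega_j,x)$ converge to a Ricci-flat K\"ahler cone $(C,\omega_C)$ of volume density $\nu(x)$. There are an adapted chart $(F_0,w)$, which is a closed embedding of an affine neighborhood $U$ of $x$, and linear maps $g_j$ commuting with $t^w$, such that the following hold for $F_j=g_jF_0$.
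\begin{enumerate}
\item We have $g_{j+1}g_j^{-1}\to2^w$. The maps $F_j$ converge to an embedding of $C$ as a normal affine variety in $\bC^N$, on which the dilations are $t^w$. Near $C_{\rm reg}$, the varieties $X_j=F_j(U)$ and their metrics converge smoothly.
\item If $n=3$, then $\omega_C$ is a smooth orbifold metric on $C\setminus\{0\}$.
\item Over compact subsets of $\bC^N$, the following hold uniformly in $j$. The gradients $|dF_j|$ are bounded. The mean value inequality holds. The forms $\omega_j$ have Lipschitz potentials on balls of a fixed size. For $R\le1$ we have $\int_{B(y,R)}|\Rm|^2\le C_0R^{2n-4}$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is the theorem of Donaldson and Sun \cite{DS17}; it is stated in this form in \cite[Section 3]{Zha24}. Their chart induces the filtration by the metric order of vanishing. By \cite{LX18} this valuation is $v_x$, and the volume density is $\nu(x)$.

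Their $F_0$ is only holomorphic. We replace it by an algebraic map with the same $k$-jet, and add elements of $\mathfrak m_x^k$ as coordinates of weight $1$ to get a closed embedding. For large $k$, these changes tend to zero after rescaling, and the chart stays adapted. Since $g_{j+1}g_j^{-1}$ is eventually expanding, the preimage under $F_j$ of a compact set lies in an $\omega_j$-ball of bounded radius.

Part (2) is \cite[Theorem 5.1]{DS14}. In (3), the first two statements are standard on non-collapsed Ricci limit spaces. The potentials are multiples of $-\log|s|^2$, where $s$ is a peak section given by the partial $C^0$ estimate \cite{DS14,DS17}. The last statement is the theorem of Jiang and Naber \cite{JN21} on $M_i$, passed to the limit by Fatou's lemma.
\end{proof}

Let $r$ be the distance to the vertex of $C$, so that $\omega_C=\pi\,dd^cr^2$. Let $\bT$ be the Zariski closure of $\{t^w\}$. The singular set of $C$ consists of the vertex and finitely many $\bT$-invariant curves $Z$. There are no such curves when the link is smooth.

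Call a polynomial $f$ \emph{regular} if it has the following two properties. It is homogeneous, of degree greater than $\max\xi_a$, for a positive integral weight $\xi$ in the Lie algebra of $\bT$. It has no critical point on $C_{\rm reg}\setminus\{0\}$ or on any $Z\setminus\{0\}$. General polynomials of sufficiently divisible degree are regular.

\begin{defn}\label{def-pv}
For each $x\in\Sigma$, choose a regular $f$ and a function $\rho\in C_c^\infty(\bC^N)$ equal to $1$ near $0$. We require that $\rho$ is a function of $f$ near each point of the curves $Z\setminus\{0\}$. Put $\rho_j=\sum_{x\in\Sigma}\rho\circ F_j$. The principal value is
\[
{\rm p.v.}\int_{X_{\rm reg}}c_n(\omega)=\lim_{j\to\infty}\int_{X_{\rm reg}}(1-\rho_j)\,c_n(\omega).
\]
\end{defn}

For example, one can take $\rho=\theta(|f|/\epsilon)\theta(|z|)$, where $\theta$ is a standard cutoff and $\epsilon$ is small. This is a smoothed Milnor tube. When the link is smooth, every cutoff is allowed.

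We now compare the algebraic data on $X$ and on $C$. Fix a Whitney stratification of $U$ adapted to $e$ and to the orbifold structure. Let $e_j$ be the function $e$ viewed on $X_j$. From now on we pass to subsequences freely.

\begin{lem}\label{lem-limit}
The conormal varieties of the strata of $X_j$ converge to cycles supported on $T^*_C$, $T^*_{\{0\}}$ and the $T^*_Z$. The limit of $e_j$ in the sense of {\rm (II)} has the form
\[
\vphi_\infty=\vphi_C+\sum_Zm_Z1_Z,
\]
where $\vphi_C$ is supported on $C$ and equals $1/|G_y|$ on $C\setminus\{0\}$. Moreover $\mu_{\vphi_\infty,w}=\mu_{e,x}$.
\end{lem}

\begin{proof}
Write $g_j=a_j2^{jw}$. Then $a_j$ commutes with $\bT$, and $\|a_j^{\pm1}\|\le2^{o(j)}$. Let $\Lambda$ be the conormal variety of a stratum, and consider the Chow point of its projective closure. Decomposing the Chow form into weight components shows that the Chow point of $2^{jw}\Lambda$ converges at an exponential rate. The affine part of its limit is $\ini_w\Lambda$. The map $a_j$ acts on the projective space of Chow forms with Lipschitz constant $2^{o(j)}$. Hence $g_j\Lambda$ and $a_j\ini_w\Lambda$ have the same subsequential limits.

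These limits are therefore $\bT$-invariant conic Lagrangian cycles over $C$. Over $C_{\rm reg}\setminus\{0\}$ the convergence is smooth. This gives the first two statements.

Let $\xi$ be a positive integral weight in the Lie algebra of $\bT$, and let $f$ be regular of $\xi$-degree $s$. The graph of $df$ meets the limit cycle only at the origin. Its intersection with $a_j\ini_w\Lambda$ is $\bC^*$-invariant, so for large $j$ it is also contained in the origin. By conservation of intersection numbers and Lemma \ref{lem-mu}(2), the two cycles have the same $\vol_{\xi,s}$. This volume is not changed by $a_j$. So $\mu_{\vphi_\infty,\xi}=\mu_{\ini_we,\xi}$. Letting the direction of $\xi$ tend to that of $w$ gives the last statement.
\end{proof}

\subsection{A transgression formula}

Let $h$ be a Hermitian metric on the tangent bundle of an $n$-dimensional complex orbifold, and let $\Theta$ be $\frac{\ii}{2\pi}$ times its curvature. Let $f$ be holomorphic with $df\ne0$ in the orbifold charts. Put $u=|df|^2_h$ and $\cF=\ker df$, and let $\Theta_\cF$ be the normalized curvature of the induced metric on $\cF$. The Gauss equation writes the $\cF$-block of $\Theta$ as $\Theta_\cF+\cA$, where $\cA$ is quadratic in the second fundamental form. Define the $(n-1,n-1)$-form
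\begin{equation}\label{eq-G}
G(h,f)=\log u\cdot\det\Theta_\cF+\int_0^1\big(\det(\Theta_\cF+\tau\cA)-\det\Theta_\cF\big)\frac{d\tau}\tau .
\end{equation}
This is a Bott--Chern form \cite{BC65} for $c_n(h)$. When $n=1$ it is $\log u$.

\begin{lem}\label{lem-trans}
Let $M$ be a compact variety which is an orbifold outside a finite set $\Sigma$. Let $\vphi$ be constructible, with $\vphi(y)=1/|G_y|$ for $y\notin\Sigma$. Let $B'\Subset B$ be neighborhoods of $\Sigma$. Let $f$ be holomorphic near $\overline B$, with finitely many stratified critical points, all in $B'$. If $\rho$ is supported in $B$ and equals $1$ near $\overline{B'}$, then for every orbifold metric $h$ on $M\setminus\Sigma$,
\[
\int_M(1-\rho)\,c_n(h)=\int_M\vphi\,d\chi-\sum_{y\in B'}\mu(\vphi,f;y)-\int_Mdd^c\rho\wedge G(h,f).
\]
\end{lem}

\begin{proof}
The number $J(\nabla)=\int(1-\rho)c_n(\nabla)$ depends only on the connection $\nabla$ near the shell $\overline B\setminus B'$. There we use the metrics $h_t=h+t\,df\otimes d\bar f$, as in Langevin's formula for the Milnor number \cite{Lgv79}.

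The splitting $\cF\oplus\cF^\perp$ and the metric on $\cF$ do not depend on $t$. The metric on $\cF^\perp$ is multiplied by $1+tu$. So the $\cF$-block of the curvature of $h_t$ is $\Theta_\cF+\cA/(1+tu)$. Also $h_t^{-1}\dot h_t$ is $u/(1+tu)$ times the projection to $\cF^\perp$. The Bott--Chern variation formula gives
\[
\frac d{dt}c_n(h_t)=-dd^c\left(\frac u{1+tu}\det\Big(\Theta_\cF+\frac{\cA}{1+tu}\Big)\right).
\]
Integrate in $t$ and substitute $\tau=1/(1+tu)$. The divergent term $\log t\cdot\det\Theta_\cF$ is closed, so it pairs to zero with $dd^c\rho$. We get
\[
\lim_{t\to\infty}J(h_t)=J(h)+\int dd^c\rho\wedge G(h,f).
\]

The Chern connections of $h_t$ converge on the shell to a connection for which $df$ is parallel. So the limit is a relative Euler number. To compute it, extend ${\rm Re}f$ from $B$ to a function $g$ on $M$ which is Morse in the orbifold charts outside $B$. The limit is then $\sum(-1)^{{\rm ind}(y)}/|G_y|$, summed over the critical points outside $B$.

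Now follow $\int_{\{g\le c\}}\vphi\,d\chi$ as $c$ increases. At each of these points it jumps by $(-1)^{{\rm ind}(y)}/|G_y|$. At a critical point $y\in B'$ it jumps by $\vphi(y)-\int_{M_{f,y}}\vphi\,d\chi=\mu(\vphi,f;y)$. The jumps add up to $\int_M\vphi\,d\chi$.
\end{proof}

On a cone, the correction terms in Lemma \ref{lem-trans} are given by the polynomial of Section \ref{sec-e}.

\begin{lem}\label{lem-cone}
Let $(V,\vphi)$ be $(C,\vphi_C)$ or $(Z,1_Z)$, and let $h$ be the restriction of $\omega_C$ to $V$. For every regular $f$ and every $s\in\bR$,
\[
\mu(\vphi,f)+\int_Vdd^c\rho\wedge G(r^{2s-2}h,f)=\mu_{\vphi,w}(s).
\]
\end{lem}

\begin{proof}
For a metric $k$ on $V\setminus\{0\}$, put $b(k)=\mu(\vphi,f)+\int_Vdd^c\rho\wedge G(k,f)$. Apply Lemma \ref{lem-trans} to a weighted projective closure of $V$, which is an orbifold away from $0$. It shows that $b(k)$ does not depend on $f$.

Let $\xi$ be a real weight in the Lie algebra of $\bT$, close to $w$. Let $h_{\xi,s}$ be the metric which equals $h$ along $\{r=1\}$ and satisfies $(t^\xi)^*h_{\xi,s}=t^{2s}h_{\xi,s}$. It is invariant under the compact torus, and $h_{w,s}=r^{2s-2}h$. Changing $s$ is a conformal change, which is linear in $s$ on $\log u$ and on $\Theta_\cF$ and does not affect $\cA$. So $b(h_{\xi,s})$ is a polynomial in $s$ of degree at most $\dim V$. It is continuous in $\xi$.

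Suppose $\xi$ is rational, and choose a regular $f$ of sufficiently divisible $\xi$-degree $s$. After twisting the $\bC^*$-action by a character, the Hermitian bundle $(TV,h_{\xi,s})$ and the section $df$ descend to the orbifold $(V\setminus\{0\})/\bC^*$. So $G(h_{\xi,s},f)$ is the pull-back of a form of top degree, and is closed. Hence
\[
b(h_{\xi,s})=\mu(\vphi,f)=\mu_{\vphi,\xi}(s).
\]
This holds for infinitely many $s$, and so for all $s$. Let $\xi\to w$.
\end{proof}

\subsection{Estimates along the singular curves of the cone}

Fix $f$ and $\rho$ as in Definition \ref{def-pv}. By Lemma \ref{lem-limit}, on any compact subset of $\bC^N\setminus\{0\}$ the function $f$ has no stratified critical point on $X_j$ for large $j$. In particular $df\ne0$ in the orbifold charts there. The next proposition is the main analytic step.

\begin{prop}\label{prop-main}
We have
\[
\lim_{j\to\infty}\int_{X_j}dd^c\rho\wedge G(\omega_j,f)=\int_Cdd^c\rho\wedge G(\omega_C,f)+\sum_Zm_Z\int_Zdd^c\rho\wedge G(\omega_C|_Z,f).
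\]
\end{prop}

\begin{proof}
Away from the curves $Z$ the convergence is smooth. So we assume $n=3$, and work in a small ball of $\bC^N$ around a point $p\in Z\setminus\{0\}$.

The metric $\omega_C|_Z$ is flat, and $f$ is a coordinate on $Z$ near $p$. Choose a holomorphic function $\sigma$ of $f$ with $\omega_C|_Z=\ii\,d\sigma\wedge d\bar\sigma$. On $X_j$, and likewise on $C$, put
\[
u=|d\sigma|^2,\qquad H=\nabla\partial\sigma,\qquad W=u^{-2/5}|H|^2 .
\]
On $C$ we have $u=1$ along $Z$, because the gradient of $\sigma$ is fixed by the isotropy group and so is tangent to $Z$. On $X_j$ we have $0<u\le C_0$, but we do not have a uniform lower bound. Constants $C_0$ may change from line to line and do not depend on $j$.

Call a sequence of measures on $X_j$ \emph{negligible} if their total variations are locally bounded and no weak limit of the total variations charges $Z$. By a \emph{thin cutoff} we mean a function $0\le\eta\le1$ on $\bC^N$ which equals $1$ on a fixed compact piece of $Z$ and is supported in its $\delta$-neighborhood. We let $j\to\infty$ first and $\delta\to0$ afterwards. For fixed $\eta$, the norms $|d\eta|$ and $|\partial\bar\partial\eta|$ on $X_j$ are bounded. By volume convergence, a sequence of functions bounded in $L^{4/3}$ is negligible.

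\medskip\noindent
{\bf Step 1:} {\it For every $\epsilon>0$, we have $u\le1+\epsilon$ near $Z$ for large $j$.}

Let $\Delta=g^{a\bar b}\partial_a\partial_{\bar b}$, and let $\kappa_j=4^{-j}\kappa$ be the Einstein constant. Then
\begin{equation}\label{eq-u}
\Delta u=|H|^2+\kappa_ju,\qquad|\partial u|^2\le u|H|^2 .
\end{equation}
On a small neighborhood of $Z$, the function $(u-1-\epsilon/2)_+$ is bounded and tends to $0$ away from $Z$, hence in $L^1$. Its Laplacian is at least $-C_0|\kappa_j|$. By the mean value inequality it tends to $0$ locally uniformly.

\medskip\noindent
{\bf Step 2:} {\it The sequence $|1-u|\,|\Rm|^2$ is negligible.}

This step follows the analysis of curvature concentration by closed currents in \cite{Tia00,CT05}. Let $q=c_2-\frac13c_1^2$. Take a unitary coframe $\theta_a$ with $d\sigma=u^{1/2}\theta_3$. Let $R_{a\bar b}$ be the trace-free parts of the curvature endomorphisms. The Einstein equation gives $\sum_aR_{a\bar a}=0$, and therefore
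\begin{align*}
4\pi^2\,q\wedge\omega_j&=\tfrac12\sum_{a,b}|R_{a\bar b}|^2\,dV,\\
4\pi^2\,q\wedge(\omega_j-\ii\,\theta_3\wedge\bar\theta_3)&=\big(|R_{1\bar3}|^2+|R_{2\bar3}|^2+|R_{3\bar3}|^2\big)\,dV .
\end{align*}
It follows that
\begin{equation}\label{eq-q}
q\wedge(\omega_j-\ii\,d\sigma\wedge d\bar\sigma)\ \ge\ (1-u)\,q\wedge\omega_j .
\end{equation}

The forms $q(\omega_j)$ define closed two-dimensional currents of bounded mass in $\bC^N$. By the support theorem for normal currents, they converge to $q(\omega_C)+m'_Z[Z]$ for a constant $m'_Z$. Write $\omega_j=\ii\partial\bar\partial\phi_j$, where $\phi_j$ converges uniformly to a potential of $\omega_C$. This potential is smooth in the orbifold charts. From
\[
\int\eta\,q\wedge\omega_j=\int\phi_j\,q\wedge\ii\partial\bar\partial\eta
\]
we get the weak convergence
\begin{equation}\label{eq-defect}
q(\omega_j)\wedge\omega_j\ \longrightarrow\ q(\omega_C)\wedge\omega_C+m'_Z\,\omega_C|_Z .
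\end{equation}
Since $\omega_C|_Z=\ii\,d\sigma\wedge d\bar\sigma$, the limit of the left side of \eqref{eq-q} does not charge $Z$. Integrate \eqref{eq-q} against a thin cutoff, and use $|1-u|\le1-u+2\epsilon$ from Step 1. This shows that $|1-u|\,q\wedge\omega_j$ is negligible. Finally $|\Rm|^2dV\le C_0(q\wedge\omega_j+\kappa_j^2dV)$.

\medskip\noindent
{\bf Step 3:} {\it The sequence $W^2$ is negligible.}

The derivative $\nabla^{0,1}H$ is a contraction of $\Rm$ with $d\sigma$. The curvature of an Einstein metric is divergence free. Hence
\[
\Delta|H|^2\ge-C_0|\Rm|\,|H|^2 .
\]
Let $b$ be a constant upper bound for $u$ on the support of $\eta$, and put $\phi=b^{1/5}-u^{1/5}\ge0$. By \eqref{eq-u},
\[
-\Delta\phi\ge\tfrac1{25}u^{-4/5}|H|^2-C_0|\kappa_j|,\qquad|\partial\phi|\le u^{-3/10}|H| .
\]
Put $\Psi=\phi\,\Delta|H|^2-|H|^2\Delta\phi$. Since $|H|^2\le C_0W$, these inequalities give
\begin{equation}\label{eq-Psi}
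W^2\le50\,\Psi+C_0\big(\phi^2|\Rm|^2+\kappa_j^2\big).
\end{equation}
On the other hand, integration by parts gives
\begin{equation}\label{eq-parts}
\int\eta^4\Psi=\int|H|^2\big(2\,{\rm Re}\langle\partial\eta^4,\partial\phi\rangle+\phi\,\Delta\eta^4\big).
\end{equation}
The last integrand is at most $C_\eta(\eta^3W^{3/2}+\eta^2W)$ in absolute value. By Young's inequality, $\int\eta^4W^2$ is bounded. As $\eta$ can be any cutoff, $W$ is locally bounded in $L^2$.

The integrand on the right of \eqref{eq-parts} is now bounded in $L^{4/3}$. So its integral converges to the corresponding integral on $C$. On $C$ everything is smooth in the orbifold charts, and we can use \eqref{eq-parts} backwards. Thus
\[
\lim_j\int_{X_j}\eta^4\Psi=\int_C\eta^4\Psi ,
\]
which tends to $0$ along thin cutoffs. For these we may take $b=1+\epsilon$, and then $\phi^2\le C_0(|1-u|+\epsilon)$. The claim follows from \eqref{eq-Psi} and Step 2. By the Cauchy--Schwarz inequality, $|\Rm|\,W$ is negligible as well.

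\medskip\noindent
{\bf Step 4:} {\it The quartic term in the second fundamental form.}

Put $\ell_c=u^{-1/2}\sum_aH_{ac}\theta_a$, and define the nonnegative $(1,1)$-forms
\[
\alpha=\ii(\ell_1\wedge\bar\ell_1+\ell_2\wedge\bar\ell_2),\qquad\gamma=\ii\,\ell_3\wedge\bar\ell_3,\qquad\beta=u(\alpha+\gamma).
\]
We claim that $u^{9/10}\alpha^2\wedge\omega_j$ is negligible. This does not follow from Step 3, because the pointwise bound is $u^{-11/10}|H|^4$.

We have $\ell_3=\partial\log u$ and $\gamma^2=0$. The form $\beta$ is $\ii$ times the Hermitian pairing of $\nabla d\sigma$ with itself. As $d\sigma$ is holomorphic,
\[
\ii\partial\bar\partial u=\beta+O(u|\Rm|),\qquad|d\beta|\le C_0u^{1/2}|\Rm|\,|H| .
\]
For $\psi=-10\,u^{-1/10}$ this gives
\[
\ii\partial\bar\partial\psi=u^{-1/10}\big(\alpha-\tfrac1{10}\gamma+O(|\Rm|)\big),\qquad|\bar\partial\psi|\le u^{-3/5}|H| .
\]
The key point is that $(\alpha-\frac1{10}\gamma)\wedge(\alpha+\gamma)=\alpha^2+\frac9{10}\alpha\wedge\gamma\ge\alpha^2$. So the form $\Xi=\ii\,\bar\partial\psi\wedge\beta\wedge\omega_j$ satisfies
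\[
u^{9/10}\alpha^2\wedge\omega_j\le d\Xi+C_0|\Rm|\,W\,dV,\qquad|\Xi|\le C_0W^{3/2}.
\]
By Step 3, $\Xi$ is bounded in $L^{4/3}$. Hence $\int\eta\,d\Xi=-\int d\eta\wedge\Xi$ converges to $\int_C\eta\,d\Xi$, which tends to $0$ along thin cutoffs. This proves the claim.

\medskip\noindent
{\bf Step 5:} {\it The sequence $G(\omega_j,\sigma)\wedge\ii\,d\sigma\wedge d\bar\sigma$ is negligible.}

Up to sign and transposition, the entries of $\cA$ are $\frac{\ii}{2\pi}\ell_c\wedge\bar\ell_d$ with $c,d\le2$. Hence
\[
|\cA|\le C_0|H|^2/u,\qquad\det\cA=\alpha^2/4\pi^2,\qquad\Theta_\cF=-\cA+O(|\Rm|).
\]
Also $0\le\alpha^2\wedge\ii\,d\sigma\wedge d\bar\sigma\le u\,\alpha^2\wedge\omega_j$. In \eqref{eq-G}, the terms quadratic in $\Rm$ occur only with the factor $\log u$. Therefore
\begin{align*}
|G\wedge\ii\,d\sigma\wedge d\bar\sigma|
&\le C_0\,u|\log u|\,|\Rm|^2dV+C_0(1+|\log u|)\big(|\Rm||H|^2dV+u\,\alpha^2\wedge\omega_j\big)\\
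&\le C_0\big(|1-u|\,|\Rm|^2+|\Rm|\,W\big)dV+C_0\,u^{9/10}\alpha^2\wedge\omega_j .
\end{align*}
The three terms are negligible by Steps 2, 3 and 4.

\medskip\noindent
{\bf Step 6:} {\it The remaining term.}

By \eqref{eq-G},
\begin{equation}\label{eq-change}
G(\omega_j,f)=G(\omega_j,\sigma)+\log|df/d\sigma|^2\cdot\det\Theta_\cF .
\end{equation}
On a level set of $f$, the form $\det\Theta_\cF$ is the Euler form of the induced metric. Let $D_c$ be the intersection of $\{f=c\}\subset\bC^N$ with a small closed ball around $p$, for $c$ near $f(p)$. It meets $Z$ transversally in one point. By (II) and Lemma \ref{lem-limit},
\begin{equation}\label{eq-slice}
\int_{D_c}e_j\,d\chi=\int_{D_c}\vphi_C\,d\chi+m_Z\qquad(j\gg1).
\end{equation}
The two integrals are the orbifold Euler characteristics of $D_c\cap X_j$ and $D_c\cap C$. They do not depend on $c$, since $f$ is an orbifold submersion. The metrics converge smoothly near $\partial D_c$. So the Gauss--Bonnet formula for orbifolds with boundary gives
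\begin{equation}\label{eq-sliceGB}
\int_{D_c\cap X_j}\det\Theta_\cF\ \longrightarrow\ \int_{D_c\cap C}\det\Theta_\cF+m_Z ,
\end{equation}
uniformly in $c$.

The level sets of $f$ define a retraction of a neighborhood of $Z\cap{\rm supp}\,d\rho$ to $Z$. We localize with a partition of unity pulled back by this retraction. Near $Z$, the form $dd^c\rho$ is a function of $\sigma$ times $\ii\,d\sigma\wedge d\bar\sigma$. So by Step 5, the integral of the first term of \eqref{eq-change} converges to its value on $C$. By \eqref{eq-sliceGB} and Fubini's theorem, the integral of the second term converges to its value on $C$ plus
\[
m_Z\int_Z\log|df/d\sigma|^2\,dd^c\rho .
\]
Since $G(\omega_C|_Z,f)=\log|df/d\sigma|^2$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm-GB}}

It suffices to show that every subsequence has a further subsequence with the stated limit. For each $x\in\Sigma$, choose balls $B'\Subset B$ around $0\in\bC^N$ such that $\rho=1$ near $\overline{B'}$ and $\rho$ is supported in $B$.

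For large $j$, the stratified critical points of $f$ on $X_j\cap\overline B$ lie in $B'$. They form a compact analytic subset of $\bC^N$, so there are finitely many. By conservation of intersection numbers,
\[
\sum_{y\in B'}\mu(e_j,f;y)=\mu(\vphi_\infty,f).
\]
Apply Lemma \ref{lem-trans} to $X$, $e$ and $\omega_j$. Since $c_n(\omega_j)=c_n(\omega)$,
\[
\int_X(1-\rho_j)\,c_n(\omega)=\int_Xe\,d\chi-\sum_{x\in\Sigma}\Big(\mu(\vphi_\infty,f)+\int_{X_j}dd^c\rho\wedge G(\omega_j,f)\Big).
\]
By Proposition \ref{prop-main} and Lemma \ref{lem-cone} with $s=1$, the term belonging to $x$ converges to
\[
\mu_{\vphi_C,w}(1)+\sum_Zm_Z\,\mu_{1_Z,w}(1)=\mu_{\vphi_\infty,w}(1).
\]
By Lemma \ref{lem-limit} this is $\mu_{e,x}(1)$, which is zero by \eqref{eq-01}. \qed

\section{Applications}\label{sec-app}

\subsection{Local Euler numbers and normalized volumes of threefolds}

\begin{proof}[Proof of Theorem \ref{thm-density}]
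We add $x$ to $\Sigma$ and keep the notation of Section \ref{sec-GB}.

We first show that the constant $m'_Z$ in \eqref{eq-defect} equals $m_Z$. On a level set of $f$, the tangent bundle of $X_j$ is smoothly isomorphic to $\cF\oplus\bC$. So $c_2(\omega_j)-\det\Theta_\cF$ restricts to the differential of a Chern--Simons form, and this form converges smoothly away from $Z$. Also $c_1(\omega_j)^2$ tends to zero uniformly. Thus \eqref{eq-sliceGB} holds with $q$ in place of $\det\Theta_\cF$. Integrating over $c$ gives $m'_Z=m_Z$. In particular $m_Z\ge0$, since $q\wedge\omega_j\ge0$.

Next we compute $\mu_{e,x}$. Put $h_s=r^{2s-2}\omega_C$ and $\vartheta=dd^c\log r^2$. Since $\omega_C$ is Ricci-flat,
\[
c_2(h_s)=c_2(\omega_C)+3(s-1)^2\vartheta^2,\qquad\frac d{ds}c_3(h_s)=-dd^c\big(\log r^2\cdot c_2(h_s)\big).
\]
By Lemmas \ref{lem-trans} and \ref{lem-cone},
\[
\frac d{ds}\mu_{\vphi_C,w}(s)=-\int_C\log r^2\;dd^c\rho\wedge c_2(h_s).
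\]
The form $c_2(h_s)$ is closed, and its contractions with the radial and Reeb fields vanish. So $\vartheta\wedge c_2(h_s)=0$, and by Stokes' theorem the last integral equals
\[
\int_{\{r=1\}}d^c\log r^2\wedge c_2(h_s)=\int_{\{r<1\}}dd^cr^2\wedge c_2(\omega_C)+3(s-1)^2\nu(x).
\]
In the same way, $\frac d{ds}\mu_{1_Z,w}=-\int_{Z\cap\{r<1\}}dd^cr^2$. Using Lemma \ref{lem-limit} and $\mu_{e,x}(1)=0$, we obtain
\begin{equation}\label{eq-cubic}
\mu_{e,x}(s)=\nu(x)(1-s)^3+E\,(1-s),
\end{equation}
where
\[
E=\frac1\pi\int_{\{r<1\}}\omega_C\wedge\Big(c_2(\omega_C)+\sum_Zm_Z[Z]\Big)\ge0 .
\]
At $s=0$ this gives $e(x)=\nu(x)+E$. In particular $E$ does not depend on the subsequence.

By \eqref{eq-defect}, the measures $c_2(\omega_j)\wedge\omega_j$ converge away from the vertex to a measure whose mass on $\{r<R\}$ is $\pi ER^2$. By Proposition \ref{prop-DS}(3), their mass on the ball of radius $\epsilon$ is $O(\epsilon^2)$. Hence the limit $E(x)$ exists and equals $E$.

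Finally, suppose that $x$ is isolated and $E=0$. Then $C$ is flat and every $m_Z$ vanishes. If there were a singular curve $Z$, the left side of \eqref{eq-slice} would be an integer, and the right side would be $1/|G_p|$ with $G_p\ne1$. So there is none, and $C$ is an isolated quotient singularity $\bC^3/\Gamma$. This singularity is rigid \cite{Sch71}. The germ $(X,x)$ degenerates to $C$ in two flat steps \cite{DS17}, so it is isomorphic to the germ of $C$.
\end{proof}

The function $e-\nu$ vanishes at quotient singularities. So Theorems \ref{thm-GB} and \ref{thm-density} give the exact error in Conjecture \ref{conj} for three-dimensional limit spaces:
\[
{\rm p.v.}\int_{X_{\rm reg}}c_3(\omega)=\int_X\nu\,d\chi+\sum_{x\in\Sigma}E(x).
\]

\subsection{Threefolds with $A_k$ singularities}

Let $X=\{z_1^2+z_2^2+z_3^2+z_4^{k+1}=0\}$. The minimizer at the origin is monomial, with the weights $w$ in the table below \cite{Li18a,LL19}. Let $d$ be the weighted order of the equation. A general homogeneous $f$ of degree $s$ and the initial form of the equation define a weighted homogeneous isolated complete intersection singularity. Terms of higher weight do not change its Milnor number. The formula of Greuel and Hamm \cite{GH78} therefore gives
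\[
P_0(s)=\frac{sd}{w_1w_2w_3w_4}\cdot\Big(\text{coefficient of }t^2\text{ in }\frac{\prod_a(1+w_at)}{(1+dt)(1+st)}\Big).
\]
Setting $s=1$, we find:
\[
\begin{array}{c|c|c|c|c|c}
k&w&d&\nu&e&e-\nu\\ \hline
1&(3/2,\,3/2,\,3/2,\,3/2)&3&16/27&40/27&8/9\\
2&(9/5,\,9/5,\,9/5,\,6/5)&18/5&125/243&425/243&100/81\\
\ge3&(2,\,2,\,2,\,1)&4&1/2&2&3/2
\end{array}
\]
For $k\ge3$ the tangent cone is the flat orbifold $\bC\times\bC^2/\{\pm1\}$, whose own local Euler number is $1/2$. The difference $3/2$ is the multiplicity $m_Z$ of its singular line. So the weights in the Gauss--Bonnet formula are not determined by the tangent cones.

A cubic threefold with a single $A_k$ point, $k\le4$, is K-stable \cite{LiuX19}, and so it is a limit space. Its smooth locus has Euler characteristic $k-7$. By Theorem \ref{thm-GB}, the integral of its Euler form is
\[
-\frac{122}{27},\qquad-\frac{790}{243},\qquad-2,\qquad-1\qquad\text{for }k=1,2,3,4 .
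\]

\begin{rem}
The function $e$ is defined for all klt pairs, but Theorem \ref{thm-GB} is proved only for limit spaces, without boundary. The proof applies to any K\"ahler--Einstein threefold for which orbifold regularity and Proposition \ref{prop-DS} hold. We do not claim that $c_3(\omega)$ is absolutely integrable, and Step 6 uses the condition on $\rho$ in Definition \ref{def-pv}. For $n\ge4$ the form $G$ is at least cubic in the curvature, so singular links would require estimates beyond $L^2$. We leave that case open.
\end{rem}

\end{document}
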